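\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\scal}{\mathrm{scal}}

\begin{document}

\title{\bf Periodic Orbits of Generic Volume-Preserving Flows on 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find periodic orbits of three-dimensional flows by means of Seiberg-Witten equations in which a closed 2-form is one of the unknowns. We prove that, on every closed 3-manifold, a $C^\infty$-generic nowhere zero volume-preserving vector field has a periodic orbit.
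\end{abstract}

\vskip.3in

Let $Y$ be a closed 3-manifold with a volume form $\mu$. A nowhere zero vector field $v$ preserving $\mu$ is equivalent to a nowhere zero closed 2-form $\iota_v\mu$. The periodic orbits of $v$ are the {\em closed characteristics} of this form, that is, the closed curves tangent to its kernel. Any such form is the restriction to $Y\times\{0\}$ of a symplectic form $\Omega$ on $Y\times[-1,1]$. We write $\Omega_s$ for the restriction of $\Omega$ to $Y\times\{s\}$.

\medskip

Periodic orbits need not exist. Irrational linear flows on $T^3$ and horocycle flows have none, and G. Kuperberg \cite{Ku} constructed volume-preserving counterexamples of class $C^1$ to the Seifert conjecture. One expects, however, that a small perturbation always creates a periodic orbit. In the $C^1$ topology this follows from the closing lemma of Pugh and Robinson \cite{PR}.

In the $C^\infty$ topology it has been proved under additional hypotheses: for Reeb flows and stable Hamiltonian structures (\cite{T3}, \cite{HT}), for flows with a global cross section (\cite{CPZ}, \cite{EH}), and for hypersurfaces in $\R^4$ or in other symplectic manifolds containing enough holomorphic curves (\cite{HZ}, \cite{S}, \cite{HV}, \cite{FH}, \cite{P}; see the survey \cite{G}). For a general exact form of non-zero helicity, Taubes \cite{T4} proved that the flow is not uniquely ergodic. We know of no earlier proof that a $C^\infty$-generic volume-preserving flow without fixed points has a periodic orbit, even on $S^3$.

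\medskip

The usual method is to place $Y$ in a closed symplectic manifold, find a holomorphic curve crossing $Y$, and stretch the neck. Two things go wrong in general. There may be no such closed manifold. If there is one, it will typically have $b^+>1$, and then the invariants that should produce the curves vanish. The curves themselves can be absent, as Beiner \cite{B} shows.

J. Lee \cite{L}, extending work of Bryan and Leung \cite{BL}, overcame the same vanishing on K\"ahler surfaces. He added to the unknowns a closed self-dual 2-form orthogonal to the K\"ahler form. This supplies the $b^+-1$ missing dimensions, and an energy identity controls the new unknown. We apply his idea to a closed 4-manifold containing $Y\times[-1,1]$ on which $\Omega$ extends only as a self-dual harmonic form $\w$. We study triples $(A,\psi,\gamma)$ satisfying
\begin{equation}\label{intro}
D_A\psi=0,\qquad \tfrac i2F_A^+=r\,\bigl(\w+\gamma-q(\psi)\bigr),
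\end{equation}
where $\gamma$ is a self-dual harmonic form orthogonal to $\w$.

The main issue is to keep $\gamma$ small, since it perturbs the flow. We do this by blowing up. The form $\w+\gamma$ has room for slightly larger symplectic balls than $\w$ does. For a suitable homology class on the blow-up, this makes the energy negative when $\gamma$ lies on a small sphere. A wall-crossing argument then gives solutions with $\gamma$ inside that sphere.

\begin{theorem}\label{thm1}
Let $Y$ be a closed 3-manifold with a smooth volume form $\mu$. In the space of smooth nowhere zero vector fields preserving $\mu$, with the $C^\infty$ topology, those having a periodic orbit contain an open and dense subset.
\end{theorem}

Often the restriction of $\gamma$ to $Y$ can be removed for cohomological reasons. We then obtain an almost existence theorem in which nothing is assumed about the ambient symplectic manifold away from $Y$.

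\begin{theorem}\label{thm2}
Let $H$ be a smooth function on a symplectic 4-manifold $(W,\Omega)$, and let $Y$ be a closed connected component of a regular level of $H$. Suppose that
\begin{enumerate}
\item[(a)] the subspace $\R\,[\Omega|_Y]$ of $H^2(Y;\R)$ is spanned by an integral class $e$, possibly zero, and
\item[(b)] the space $e^\perp=\{x\in H^1(Y;\Q)\,|\,x\cup e=0\}$ is the sum of two subspaces on each of which the triple cup product vanishes.
\end{enumerate}
Then almost every level of $H$ near $Y$ carries a periodic orbit.
\end{theorem}

Condition (b) holds whenever $b_1(Y)\le 4$, and both conditions hold for rational homology spheres. Condition (a) cannot be dropped (Example~\ref{examples}). We do not know whether (b) can be dropped, and we do not prove that periodic orbits are generically dense.

\medskip

Both theorems follow from the next one. Recall that the {\em helicity} of an exact 2-form $d\theta$ on an oriented $Y$ is $\int_Y\theta\wedge d\theta$. We identify forms on $Y$ with their pullbacks to $Y\times[-1,1]$.

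\begin{theorem}\label{thm3}
Let $Y$ be a closed connected 3-manifold, $\Omega$ a symplectic form on $N=Y\times[-1,1]$, and $V$ a finite-dimensional space of closed 2-forms on $Y$. Suppose that $N$ is a separating collar in a closed connected oriented smooth 4-manifold $X_0$, and that the image $I$ of $H^2(X_0;\R)$ in $H^2(Y;\R)$ satisfies
$$[\Omega_0]\in I\subset \R\,[\Omega_0]+[V].$$
If $\Omega_0$ is exact, suppose also that its helicity is non-zero and that $V=0$. Then every neighborhood of $0$ in $V$ contains a form $\rho$ such that $\Omega_s+\rho$ has a closed characteristic for almost every $s$ in some neighborhood of $0$.
\end{theorem}

\vskip.2in

Section 1 gives the energy identity for the equations and describes their limit as $r\to\infty$. The estimates there are integral versions of those of Taubes (\cite{T1}, \cite{T2}). Section 2 constructs the closed manifold, the parameter space and the family of blow-ups. Section 3 uses family wall crossing, as in Kronheimer \cite{Kr} and Li and Liu \cite{LL}, to produce holomorphic currents whose area stays bounded as the neck is stretched. Section 4 extracts closed characteristics and proves the three theorems.

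Stretching Seiberg-Witten curves along a hypersurface goes back to Chen \cite{C}, and the passage from an area bound to almost every level goes back to Struwe \cite{S} (see also \cite{FH}, \cite{P}). Ball packings are used to estimate the action of periodic orbits in \cite{EH}. The appendix compares our family with Lee's.

\vskip1cm

\section{The perturbed equations}

Let $(X,g)$ be a closed connected oriented Riemannian 4-manifold. We normalize the norm on 2-forms by $f\wedge f=2(|f^+|^2-|f^-|^2)\,dv$, so that a K\"ahler form has norm one. Fix a spin$^c$ structure with first Chern class $c$. For a spin$^c$ connection $A$, let $f=\frac i2F_A$, where $F_A$ is the curvature of the determinant line bundle. Thus $f$ is a real closed form in the class $\pi c$.

For a self-dual form $\sigma$, let $H(\sigma)$ be $\frac i2$ times Clifford multiplication by $\sigma$ on $S^+$. It is Hermitian, with eigenvalues $\pm|\sigma|$. Define the self-dual form $q(\psi)$ by $\langle\sigma,q(\psi)\rangle=\langle H(\sigma)\psi,\psi\rangle$. Then $|q(\psi)|=|\psi|^2$ and $H(q(\psi))\psi=|\psi|^2\psi$.

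\begin{defn}
Let $\eta$ be a closed self-dual form and let $r\ge1$. A {\em solution} for $(g,\eta,r)$ is a pair $(A,\psi)$ with
\begin{equation}\label{SW}
D_A\psi=0,\qquad f^+=r\,\bigl(\eta-q(\psi)\bigr).
\end{equation}
\end{defn}

The form $\eta$ is allowed to have zeros. We write $\Delta=d^*d$ on functions.

\begin{prop}\label{pointwise}
Every solution satisfies
\begin{enumerate}
\item[(a)] $\nabla_A^*\nabla_A\psi+\frac14\scal\,\psi+2r\bigl(|\psi|^2-H(\eta)\bigr)\psi=0$,
\item[(b)] $f\wedge\eta=\bigl(|\nabla_A\psi|^2+\frac2r|f^+|^2+\frac12\Delta|\psi|^2+\frac14\scal\,|\psi|^2\bigr)\,dv$.
\end{enumerate}
\end{prop}

\pf The Weitzenb\"ock formula reads $D_A^*D_A=\nabla_A^*\nabla_A+\frac14\scal-2H(f^+)$ (see \cite{KM}). This gives (a). Pair it with $\psi$ and substitute $q(\psi)=\eta-f^+/r$ in the term $-2\langle f^+,q(\psi)\rangle$. Since $2\langle f^+,\eta\rangle\,dv=f\wedge\eta$, we get (b). \QED

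\begin{cor}\label{energy}
There is a constant $C$, uniform over compact families of $(g,\eta)$ and independent of $r$ and of the spin$^c$ structure, such that every solution satisfies $|\psi|\le C$ and
$$\int_X|\nabla_A\psi|^2+\frac2r|f^+|^2\ \le\ \pi\,c\cdot[\eta]+C,\qquad
\pi^2\,c\cdot c=2\int_X|f^+|^2-|f^-|^2 .$$
\end{cor}

\pf By (a), at a non-zero maximum of $|\psi|$ we have $2r(|\psi|^2-|\eta|)\le-\frac14\scal$. This bounds $\psi$. Now integrate (b) and $f\wedge f$. \QED

To pass to the limit we use the following theorem of Parise, Pigati and Stern \cite[Theorem 1.2]{PPS}.

\begin{theorem}\label{PPS}
Let $(u_n,\nabla_n)$ be sections and unitary connections on a Hermitian line bundle over a closed oriented Riemannian manifold, with $|u_n|\le1$ and with curvatures $F_n$. Suppose that $r_n\to\infty$ and that
$$\int|\nabla_nu_n|^2+r_n^{-1}|F_n|^2+r_n(1-|u_n|^2)^2$$
is bounded. Put $j_n={\rm Im}(\bar u_n\nabla_nu_n)$. Then a subsequence of $iF_n+dj_n$ converges, as currents, to $2\pi$ times an integral cycle of codimension two.
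\end{theorem}

The hypothesis $|u_n|\le1$ can be replaced by a uniform bound: truncating $u_n$ and smoothing changes $j_n$ by a form tending to zero in $L^1$. The theorem also applies in the interior of a compact collar $Y\times[s_0,s_1]$. To see this, choose a gauge with no $ds$ component, reflect across the boundary, and smooth.

\medskip

On an open set where $|\eta|=1$, the pair $(g,\eta)$ determines an almost K\"ahler structure $J$. Its anticanonical bundle $K^{-1}$ has a canonical connection, and we let $f_J$ be $\frac i2$ times its curvature. A {\em $J$-holomorphic current} is a closed, locally integer rectifiable 2-current whose tangent planes are almost everywhere positively oriented complex lines.

\begin{prop}\label{limit}
Let $(A_n,\psi_n)$ be solutions for $(g_n,\eta_n,r_n)$ in a fixed spin$^c$ structure. Suppose that $(g_n,\eta_n)\to(g,\eta)$ smoothly and that $r_n\to\infty$.
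\begin{enumerate}
\item[(a)] For every smooth function $\chi\ge0$,
$$\liminf\int_X\chi\,f_n\wedge\eta_n\ \ge\ \int_X\bigl(\tfrac12\Delta\chi+\tfrac14\scal\,\chi\bigr)\,|\eta|\,dv .$$
\item[(b)] Suppose that $|\eta_n|=1$ on an open collar $U$. Then a subsequence of $f_n$ converges on $U$, as currents, to $f_J+2\pi T$, where $T$ is a $J$-holomorphic current.
\end{enumerate}
\end{prop}

\pf We drop the index $n$. By (\ref{SW}), $\bigl||\psi|^2-|\eta|\bigr|\le|f^+|/r$. So Corollary~\ref{energy} gives
\begin{equation}\label{bounds}
\int_X|\nabla_A\psi|^2+r^{-1}|f|^2+r\bigl(|\psi|^2-|\eta|\bigr)^2\ \le\ C .
\end{equation}
In particular $|\psi|^2\to|\eta|$ in $L^2$, and (a) follows from Proposition~\ref{pointwise}b.

Over $U$, split $S^+=E\oplus(E\otimes K^{-1})$ into the $+1$ and $-1$ eigenbundles of $H(\eta)$, and write $\psi=(u,\beta)$. We recall three standard facts from \cite{T1}. The connection $A$ is equivalent to a connection on $E$, whose curvature $F$ satisfies $f=f_J+iF$. The Dirac equation is $\bar\partial u+\bar\partial^*\beta=0$. Finally, $\nabla_A$ differs from the diagonal connection $\nabla$ by a tensor depending only on $(g,\eta)$. Hence the second component of Proposition~\ref{pointwise}a is
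$$\nabla^*\nabla\beta+2r\bigl(|\psi|^2+1\bigr)\beta=O\bigl(|\nabla_A\psi|+|\psi|\bigr).$$
Pair this with $\chi^2\beta$, where $\chi$ has compact support in $U$. By (\ref{bounds}),
$$\|\chi\nabla\beta\|_{L^2}^2+2r\|\chi\beta\|_{L^2}^2\le C\,\|\chi\beta\|_{L^2}.$$
So $r\beta$ is bounded in $L^2_{loc}$, and $\nabla\beta\to0$ in $L^2_{loc}$. The Dirac equation then gives $\bar\partial u\to0$ in $L^2_{loc}$.

These estimates and (\ref{bounds}) allow us to apply Theorem~\ref{PPS} to $(u,\nabla)$ on compact subcollars. The form $j={\rm Im}(\bar u\nabla u)$ equals $\pm\frac12Jd|u|^2+O(|\bar\partial u|)$, and $|u|^2\to1$ in $L^2_{loc}$. Therefore $j\to0$ as a current. Thus a subsequence of $f$ converges to $f_J+2\pi T$, with $T$ closed and locally integer rectifiable.

The mass measure of $T$ is singular with respect to $dv$. The $J$-anti-invariant part of $f$ is $O(r|u||\beta|)$, which is bounded in $L^2_{loc}$. So the anti-invariant part of $T$ is also absolutely continuous, and hence is zero. By (a), the measure $T\wedge\eta$ is bounded below by a continuous density. Being singular, it is non-negative. Thus the self-dual part of almost every tangent plane of $T$ is a positive multiple of $\eta$. Such a plane is a positively oriented complex line. \QED

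\vskip1cm

\section{A family of closed forms around a hypersurface}

From now until the end of the proof of Theorem~\ref{thm3}, we assume its hypotheses. Orient $X_0$ by $\Omega^2$, orient $Y$ accordingly, and put $N_w=Y\times[-w,w]$. In both cases of the theorem there is a 1-form $\theta$ on $N$ with
\begin{equation}\label{theta}
d\theta=\kappa\,\Omega,\qquad h=\int_{Y\times\{0\}}\theta\wedge\Omega\ \ne\ 0 .
\end{equation}
Here $\kappa=1$ if $\Omega_0$ is exact. Otherwise $\kappa=0$, and $\theta$ exists by Poincar\'e duality.

We will often use the following fact. Where a 2-form has positive square, the metrics making it self-dual are the sections of a bundle with contractible fibers. So if we modify a self-dual form on a region where it stays symplectic, we can modify the metric on that region to keep it self-dual. The same is true in families.

\medskip

The first step is to extend $\Omega$.

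\begin{prop}\label{close}
There is a connected sum $X=X_0\,\#\,n\,\CP^2$, formed at points outside $N$, with a metric $g$ and a closed self-dual form $\w$ that equals $\Omega$ on $N$.
\end{prop}

\pf Since $[\Omega_0]\in I$, the form $\Omega$ extends to a closed form $\Omega'$ on $X_0$. It is symplectic on a neighborhood of a slightly larger closed collar $N'$. Choose a metric for which $\Omega'$ is self-dual near $N'$. Its anti-self-dual part $\xi$ is then supported outside $N'$.

Using Riemann sums, approximate $\xi$ weakly by finite sums $\xi'=\sum\sigma_j\delta_{x_j}$. Here the points $x_j$ lie outside $N'$ and the $\sigma_j$ are non-zero and anti-self-dual. By unique continuation, evaluation at finitely many fixed points outside $N'$ is injective on anti-self-dual harmonic forms. By adding small terms at those points, we can arrange that $\xi'-\xi$ is orthogonal to all such forms. Let $G$ be the Green's operator of the Hodge Laplacian, and set $\varphi=2d^*G(\xi'-\xi)$. Then $(d\varphi)^-=\xi'-\xi$. So $\Omega'+d\varphi$ is closed and self-dual away from the $x_j$.

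The Green's kernel is smooth off the diagonal, so $\varphi\to0$ smoothly on compact subsets of the interior of $N'$ as the approximation improves. We may therefore cut $\varphi$ off to zero on $N$ while keeping the form symplectic on $N'$.

It remains to remove the poles. In normal coordinates $x$ at $x_j$, the leading term of the Green's kernel is a multiple of $|x|^{-2}$. Hence
$$\varphi=C|x|^{-4}\,\iota_x\sigma_j+O(|x|^{-2}),$$
where $C\ne0$ and the derivative of the error is $O(|x|^{-3})$. In the inverted coordinate $y=x/|x|^2$, the leading term is $C\iota_y\sigma_j$. So for large $|y|$,
$$\Omega'+d\varphi=2C\sigma_j+d\varphi',\qquad|\varphi'|=O(1),\qquad|d\varphi'|=O(|y|^{-1}),$$
where $\sigma_j$ is regarded as a constant form in $y$. Cut off $\varphi'$ at a large radius. The form stays symplectic there, and becomes a standard symplectic form on $\R^4$ near infinity. Its square is positive on $X_0$ because inversion reverses orientation. A symplectic cut along a large sphere now replaces the end by a line. This is a connected sum with $\CP^2$. All modifications took place where the form is symplectic, so we can adjust the metric. \QED

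The image of $H^2(X;\R)$ in $H^2(Y;\R)$ is still $I$. Let $X_+$ and $X_-$ be the two sides of $Y\times\{0\}$.

\begin{defn}
The parameter space $\HH$ is the space of self-dual harmonic forms $\gamma$ on $X$ with $\int_X\gamma\wedge\w=0$. It has dimension $b^+(X)-1$. Let $B\subset\HH$ be the closed ball of radius $\delta$ in the $L^2$ norm.
\end{defn}

Where $\w\ne0$, let $\gamma^\perp$ be the part of $\gamma$ pointwise orthogonal to $\w$. This is the anti-invariant part of $\gamma$ for the almost complex structure defined by $(g,\w)$. Put
$$Q(\gamma)=\int_{\{\w\ne0\}}\gamma^\perp\wedge\gamma^\perp=\int_{\{\w\ne0\}}\Bigl(\gamma^2-\frac{(\w\wedge\gamma)^2}{\w^2}\Bigr).$$

\begin{lemma}\label{Q}
$Q$ is positive definite on $\HH$.
\end{lemma}

\pf If $Q(\gamma)=0$, then $\gamma=t\w$ on $N$ for some function $t$. Since $dt\wedge\w=0$, the function $t$ is constant. By unique continuation $\gamma=t\w$ on $X$, and then $t=0$ because $\int\gamma\wedge\w=0$. \QED

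Next we put $\gamma$ in a normal form on a thin neck, without disturbing $\w\wedge\gamma$ elsewhere.

\begin{lemma}\label{normal}
There are linear maps $b:\HH\to\R$ and $\rho:\HH\to V$ with the following property. For each small $w>0$ there are closed forms $\gamma'$, depending linearly on $\gamma$, such that
\begin{enumerate}
\item[(a)] $\gamma-\gamma'$ is the differential of a 1-form supported in the interior of $N$,
\item[(b)] $\gamma'=b(\gamma)\,\Omega+\rho(\gamma)$ on $N_w$,
\item[(c)] $\w\wedge\gamma'=\w\wedge\gamma$ outside $N_{2w}$, and
\item[(d)] $|\gamma'|\le C\|\gamma\|$ pointwise, with $C$ independent of $w$.
\end{enumerate}
\end{lemma}

\pf It suffices to treat a basis of $\HH$. By the hypothesis on $I$, we can write $\gamma=b\,\Omega+\rho+d\varphi$ on $N$. Replacing $(b,\varphi)$ by $(b-t\kappa,\varphi+t\theta)$ and using (\ref{theta}), we may assume that $\int_{Y\times\{0\}}\varphi\wedge\Omega=0$. Then, at the points of $Y\times\{0\}$,
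$$\varphi\wedge\Omega=d\Xi_0+ds\wedge\Xi_1$$
for some 2-forms $\Xi_0$ and $\Xi_1$ on $Y$.

Let $\chi$ equal $1$ on $[-1,1]$ and have support in $(-2,2)$. Wedging with $\Omega$ is an isomorphism from 1-forms to 3-forms, so we can define $\varphi_0$ by
$$\varphi_0\wedge\Omega=d\bigl(\chi(2s)\,(\Xi_0+s\,\Xi_1)\bigr).$$
Then $d\varphi_0\wedge\Omega=0$, and $\varphi-\varphi_0=O(|s|)$. The form
$$\gamma'=\gamma-d\bigl(\varphi_0+\chi(s/w)(\varphi-\varphi_0)\bigr)$$
has the four properties. \QED

Put $\w_\gamma=\w+\gamma'$. Fix a large constant $K$ and let
$$M=\{\,|\w|>K\delta\,\}\setminus N_{2w},\qquad M_\pm=M\cap X_\pm .$$
By Lemma~\ref{normal}d, if $\delta$ is small then $\w_\gamma$ is symplectic on $M\cup N$ for all $\gamma\in B$. The next identity is what will control $\gamma$. In it, $\sqrt{\w^2\,\w_\gamma^2}$ is the geometric mean of two volume forms.

\begin{lemma}\label{gain}
For $\gamma\in B$,
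$$\int_M\sqrt{\w^2\,\w_\gamma^2}\ =\ \int_X\w^2+\tfrac12Q(\gamma)+o(\delta^2)+O(w).$$
The term $o(\delta^2)$ is uniform in $w$, and the term $O(w)$ is uniform in $\delta$.
\end{lemma}

\pf On $M$, Taylor's formula gives
$$\sqrt{\w^2\,\w_\gamma^2}=\w\wedge\w_\gamma+\frac12\Bigl(\gamma'^{\,2}-\frac{(\w\wedge\gamma')^2}{\w^2}\Bigr)+O\Bigl(\frac{\delta^3}{|\w|}\Bigr).$$
The last term integrates to $o(\delta^2)$ by dominated convergence, since $\delta/|\w|\le1/K$ on $M$. The other two terms are $O(\delta^2)$ on the set $\{0<|\w|\le K\delta\}$, whose volume tends to zero, and they are bounded on $N_{2w}$. So we may integrate them over all of $\{\w\ne0\}$. The first gives $\int\w^2$. By Stokes' theorem $\int_N\gamma'^{\,2}=\int_N\gamma^2$. Together with Lemma~\ref{normal}c, this shows that the second gives $\frac12Q(\gamma)+O(w)$. \QED

We convert this gain into a statement about cohomology by packing $M$ with balls. A standard symplectic 4-ball of capacity $\lambda$ has $\int\w^2=\lambda^2$. We use one fact about packings: a symplectic 4-cube contains two disjoint equal balls filling an arbitrarily large fraction of its volume (\cite{MP}, \cite{Tr}).

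\begin{lemma}\label{pack}
Let $U$ be $M_+$ or $M_-$, and let $\ep>0$. There are finitely many constants $\nu_i>0$ and a smooth family, parameterized by $\gamma\in B$, of disjoint symplectic embeddings of closed balls of capacities $\lambda_i(\gamma)>0$ into $(U,\w_\gamma)$, such that
$$\sum\nu_i^2<\int_U\w^2,\qquad\sum\nu_i\lambda_i(\gamma)>\int_U\sqrt{\w^2\,\w_\gamma^2}-\ep\quad\mbox{for all }\gamma\in B .$$
\end{lemma}

\pf Let $\ep'>0$ be small, and identify $\HH$ with $\R^d$. Choose disjoint open coordinate balls $U_1,\dots,U_m$ with closures in $U$, each of volume less than $\ep'$, which cover $U$ up to a set of volume less than $\ep'$. We will place $n$ balls in each $U_j$ and give each of them the weight $\nu$ defined by $n\nu^2=(1-\ep')\int_{U_j}\w^2$.

Fix $\gamma_0\in B$. Almost all of $(U_j,\w_{\gamma_0})$ is filled by finitely many disjoint Darboux cubes. By Moser's argument these persist smoothly for $\gamma$ near $\gamma_0$. Subdivide them into very small cubes and pack those. For every large $n$, we obtain a smooth family, for $\gamma$ near $\gamma_0$, of packings of $U_j$ by $n$ equal balls of capacity $\lambda$ with $n\lambda^2\ge(1-\ep')\int_{U_j}\w_\gamma^2$. Call such packings {\em dense}. For them the Cauchy-Schwarz inequality gives
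\begin{equation}\label{CS}
n\nu\lambda\ \ge\ (1-\ep')\int_{U_j}\sqrt{\w^2\,\w_\gamma^2}.
\end{equation}
Since $B$ is compact, we can fix one $n$ and one $t>0$ such that, for every $j$, smooth families of dense packings exist over a neighborhood of every coordinate cube of side $t$ in $B$.

Let $B_j$ be the set of points of $B$ all of whose coordinates are at distance at least $t/4m$ from $jt/m+t\Z$. It is a finite disjoint union of compact convex sets, each lying in a cube of side $t$. Choose a family of dense packings of $U_j$ near each of these sets.

We extend this family over $B$, allowing the balls to shrink. After shrinking, a family of packings is determined up to homotopy by the centers of the balls and the symplectic frames at the centers. These data form a fiber bundle over $B$ with connected fiber. Any section over a convex set is therefore homotopic to the restriction of one fixed global section. Using these homotopies in disjoint neighborhoods of the components of $B_j$ gives the extension.

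For each coordinate of $\gamma$, the condition defining $B_j$ fails for at most one $j$. So each $\gamma$ lies outside at most $d$ of the sets $B_j$, and (\ref{CS}) holds for all but at most $d$ values of $j$. The total loss is $O\bigl((d+1)\ep'\bigr)$, which is less than $\ep$ if $\ep'$ is small. \QED

Apply Lemma~\ref{pack} to both $M_+$ and $M_-$, and symplectically blow up all the balls. The blow-ups form a smooth bundle over $B$. Trivialize it by diffeomorphisms which are the identity outside the sets $U_j$. We obtain a manifold $\widetilde X$, with exceptional classes $E_i$, and a smooth family of closed forms $\eta_\gamma$. Each $\eta_\gamma$ is self-dual for a metric $g_\gamma$ depending smoothly on $\gamma$, and
$$[\eta_\gamma]=[\w]+[\gamma]-\sum\lambda_i(\gamma)E_i,\qquad
\eta_\gamma=(1+b)\,\Omega+\rho\ \ \mbox{on }N_w .$$
Here $b=b(\gamma)$ and $\rho=\rho(\gamma)$ are $O(\delta)$. Define the class
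$$a=[\w]-\sum\nu_iE_i\ \in\ H^2(\widetilde X;\R).$$

A {\em step function} is a smooth function $\chi$ on $\widetilde X$ which is a monotone function of $s$ on $N_{w/2}$, equals $0$ on one side of $N_{w/2}$, and equals $1$ on the other side. There are two kinds, increasing and decreasing. For a step function, put
$$\zeta_{\gamma,\chi}=\kappa\,\chi\,\eta_\gamma+(1+b)\,d\chi\wedge\theta .$$
This form is closed, because $\rho=0$ when $\kappa=1$. Its cohomology class depends only on $\gamma$ and on the kind of $\chi$.

\begin{prop}\label{family}
Choose $\delta$ small, and then $w$ and $\ep$ small. Then
\begin{enumerate}
\item[(a)] $a\cdot a>0$, and $a$ is orthogonal to $\HH$,
\item[(b)] $a\cdot[\eta_0]>0$, while $a\cdot[\eta_\gamma]<0$ for all $\gamma\in\partial B$, and
\item[(c)] for one of the two kinds of step function, $a\cdot[\zeta_{\gamma,\chi}]\le-\frac12|h|$ for all $\gamma\in B$.
\end{enumerate}
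\end{prop}

\pf Part (a) holds because $\sum\nu_i^2<\int\w^2$. Next,
$$a\cdot[\eta_\gamma]=\int_X\w^2-\sum\nu_i\lambda_i(\gamma).$$
At $\gamma=0$ this is positive by the Cauchy-Schwarz inequality, since $\sum\lambda_i(0)^2\le\int\w^2$. By Lemmas~\ref{gain} and \ref{pack}, it is at most $-\frac12Q(\gamma)+o(\delta^2)+O(w)+2\ep$. By Lemma~\ref{Q}, this is negative on $\partial B$ for our choices.

For (c), suppose that $\chi=1$ on the side $X_\pm$, and let $\sum_\pm$ denote the sum over the balls on that side. Then
$$a\cdot[\zeta_{\gamma,\chi}]=\kappa\Bigl(\int_X\chi\,\w\wedge\w_\gamma-{\sum}_\pm\,\nu_i\lambda_i(\gamma)\Bigr)+(1+b)\int_Nd\chi\wedge\theta\wedge\Omega .$$
Both $\int\chi\,\w\wedge\w_\gamma$ and $\int_{M_\pm}\sqrt{\w^2\w_\gamma^2}$ equal $\int_{X_\pm}\w^2+O(\delta+w)$. So by Lemma~\ref{pack} the first term is at most $O(\delta+w)+\ep$. The second term is $h+O(\delta+w)$ for increasing $\chi$ and $-h+O(\delta+w)$ for decreasing $\chi$. Choose the kind for which it is negative. \QED

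We fix these choices, and from now on use only step functions of the kind in (c).

\vskip1cm

\section{Family wall crossing}

We first describe the stretched metrics. On $N_w$ write $\eta_\gamma=\eta_{\gamma,s}+ds\wedge\ell$, where $\eta_{\gamma,s}=(1+b)\Omega_s+\rho$ and $\ell$ is a 1-form on $Y$ depending on $(\gamma,s)$. Let $v=v_{\gamma,s}$ be the vector field spanning the kernel of $\eta_{\gamma,s}$, normalized by $\ell(v)=1$. The tangent bundle of $N_w$ is the $\eta_\gamma$-orthogonal sum of ${\rm span}(\partial_s,v)$ and $\ker\ell\subset TY$.

Fix compatible complex structures on $\ker\ell$, depending smoothly on $(\gamma,s)$. Fix a smooth function $\sigma(s)\ge0$ which is positive exactly for $|s|<w/2$. For $L\ge0$, extend the complex structure on $\ker\ell$ to an $\eta_\gamma$-compatible structure $J_{\gamma,L}$ by
\begin{equation}\label{stretch}
J_{\gamma,L}\,\partial_s=\bigl(1+L\sigma(s)\bigr)\,v .
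\end{equation}
We may assume that $g_\gamma$ is the almost K\"ahler metric of $J_{\gamma,0}$ on $N_w$. Let $g_{\gamma,L}$ be the almost K\"ahler metric of $J_{\gamma,L}$ on $N_w$, and $g_\gamma$ elsewhere. The form $\eta_\gamma$ is self-dual for all these metrics, and they depend on $L$ only over $N_{w/2}$.

Fix a cutoff function $\tau:\widetilde X\to[0,1]$ which is supported in the interior of $N_w$ and equals $1$ near $N_{w/2}$.

\begin{lemma}\label{uniform}
There is a constant $C_0$, independent of $L$ and of the spin$^c$ structure, with the following property. Suppose that there are solutions for $(g_{\gamma_n,L_n},\eta_{\gamma_n},r_n)$ in a fixed spin$^c$ structure, where $r_n\to\infty$ and $(\gamma_n,L_n)\to(\gamma,L)$. Then there is a $J_{\gamma,L}$-holomorphic current $T$ in the interior of $N_w$ such that, for all step functions $\chi$,
\begin{align}
0\ \le\ 2\pi\,T(\tau\eta_\gamma)\ &\le\ \pi\,c\cdot[\eta_\gamma]+C_0,\label{area}\\
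2\pi(1+b)\,T(d\chi\wedge\theta)\ &\le\ \pi\,c\cdot[\zeta_{\gamma,\chi}]+C_0.\label{cross}
\end{align}
\end{lemma}

\pf Let $T$ be given by Proposition~\ref{limit}b, and write $f_L$ for the form $f_J$ of $J_{\gamma,L}$. Let $\zeta$ be $\eta_\gamma$ or $\zeta_{\gamma,\chi}$, and let $\zeta_n$ be the corresponding form for $\gamma_n$. Then
$$\pi\,c\cdot[\zeta_n]=\int(1-\tau)\,f_n\wedge\zeta_n+\int\tau\,f_n\wedge\zeta_n .$$

On each side of $N_{w/2}$, the form $\zeta_n$ is either $0$ or $\eta_{\gamma_n}$. Apply Proposition~\ref{limit}a to the restriction of $1-\tau$ to that side. The metric on its support does not depend on $L$. So the lower limit of the first integral is bounded below by a constant independent of $L$, $\chi$ and $c$.

The second integral tends to $\int\tau f_L\wedge\zeta+2\pi T(\tau\zeta)$. The structures $J_{\gamma,L'}$ with $0\le L'\le L$ agree outside $N_{w/2}$. So by transgression, $f_L-f_0$ is the differential of a 1-form supported in $N_{w/2}$. Since $\zeta$ is closed, $\int\tau f_L\wedge\zeta=\int\tau f_0\wedge\zeta$. This is bounded independently of $L$ and $\chi$, because $\int|\chi'(s)|\,ds=1$.

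Thus $2\pi T(\tau\zeta)\le\pi c\cdot[\zeta]+C_0$. Since $T\wedge\eta_\gamma\ge0$, both inequalities follow. \QED

Solutions will come from the following special case of the family wall-crossing formula \cite{LL}. For a metric $g$, let $H^+_g\subset H^2$ be the space of self-dual harmonic forms, and let $c^+$ be the projection of $c$ to $H_g^+$. Over a ball of parameters, the bundle of the spaces $H^+_g$ is trivial.

\begin{lemma}\label{wall}
Let $(g_z,\eta_z,r_z)$ be a family parameterized by a closed ball $Z$ of dimension $b^+$, and suppose that the Dirac operator has positive index. Suppose that
$$P(z)=r_z[\eta_z]-\pi c^+\in H^+_{g_z}$$
is non-zero on $\partial Z$ and has odd degree there. Then there is a solution for some $z\in\partial Z$.
\end{lemma}

\pf Suppose not, and let $p>0$ be the complex index. Write $A$ as a fixed connection plus a coclosed 1-form, and require that 1-form to be orthogonal to the harmonic forms. The remaining gauge group is $S^1$. Impose also $p-1$ complex linear conditions on $\psi$. With $z$ as an unknown, the solution set is compact, and its quotient by $S^1$ has virtual dimension
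$$(2p-1+b_1-b^+)+b^+-b_1-2(p-1)=1 .$$
There is one solution with $\psi=0$ over each zero of $P$, and there are no others.

Make a small generic $S^1$-equivariant perturbation. There are still no solutions over $\partial Z$. The zeros of $P$ become nondegenerate, and their number is odd. At each reducible solution the constrained Dirac operator is onto, with kernel a complex line, so that solution is the endpoint of exactly one arc. The irreducible solutions form a 1-manifold. We obtain a compact 1-manifold with an odd number of boundary points, which is impossible. \QED

\begin{theorem}\label{currents}
There is a constant $C_1$ with the following property. For every $L\ge0$ there are a parameter $\gamma\in B$ and a $J_{\gamma,L}$-holomorphic current $T$ in the interior of $N_w$ such that
$$T(\tau\eta_\gamma)\le C_1\qquad\mbox{and}\qquad T(d\chi\wedge\theta)\le-1\quad\mbox{for every step function }\chi .$$
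\end{theorem}

\pf The first Chern classes of spin$^c$ structures form a coset of a lattice in $H^2(\widetilde X;\R)$. So for each $k$ there is one with $c=ka+O(1)$. By Proposition~\ref{family}, we can fix $k$ so large that the following hold.

\begin{enumerate}
\item The Dirac operator has positive index. This is because $c\cdot c$ grows like $k^2\,a\cdot a$.
\item There is no solution for $(g_\gamma,\eta_\gamma,1)$ with $\gamma\in B$. Indeed, Corollary~\ref{energy} would give $c\cdot c=O(k)$.
\item There is no solution for $(g_\gamma,\eta_\gamma,r)$ with $\gamma\in\partial B$ and $r\ge1$. This follows from Corollary~\ref{energy}, since $c\cdot[\eta_\gamma]\to-\infty$ uniformly on $\partial B$.
\item $\pi c\cdot[\eta_\gamma]+C_0<0$ for $\gamma\in\partial B$, and $\pi c\cdot[\zeta_{\gamma,\chi}]+C_0\le-2\pi(1+b)$ for $\gamma\in B$.
\item For the metrics $g_\gamma$ with $\gamma\in B$, we have $\pi\,a\cdot c^+>|a\cdot[\eta_\gamma]|$. This is because $a\cdot a^+\ge a\cdot a>0$.
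\end{enumerate}

None of these conditions involves $L$. Now fix $L$. By (4), (\ref{area}) and compactness, for all large $R$ there is no solution for $(g_{\gamma,L'},\eta_\gamma,R)$ with $\gamma\in\partial B$ and $0\le L'\le L$.

Let $Z=B\times[0,2]$. As the second coordinate goes from $0$ to $1$, let $r$ go from $1$ to $R$ with the metric $g_\gamma$ fixed. As it goes from $1$ to $2$, keep $r=R$ and let the metric go from $g_{\gamma,0}$ to $g_{\gamma,L}$. We have just shown that there are no solutions on $\partial Z$ outside the top face $B\times\{2\}$.

We compute the degree of $P$ for large $R$. By Proposition~\ref{family}a, $\R a\oplus\HH$ is a maximal positive definite subspace of $H^2(\widetilde X;\R)$. Orthogonal projection onto it therefore identifies it with every $H^+_g$. Outside the top face we have $a\cdot P<0$. Where the metric is $g_\gamma$, this follows from (5) and Proposition~\ref{family}b. On $\partial B\times[1,2]$, it follows from Proposition~\ref{family}b because $R$ is large. On the top face, the projection of $P/R$ is uniformly close to
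$$\gamma\ \longmapsto\ \frac{a\cdot[\eta_\gamma]}{a\cdot a}\,a+\gamma .$$
This map has no zeros, and it meets the ray $\R_+a$ only at $\gamma=0$, where it does so transversely. Hence $P$ has degree $\pm1$ on $\partial Z$. When $\HH=0$ the same argument applies, with $\partial B$ empty.

By Lemma~\ref{wall}, for every large $R$ there is a solution for $(g_{\gamma,L},\eta_\gamma,R)$ with some $\gamma\in B$. Let $R\to\infty$, pass to a subsequence along which $\gamma$ converges, and apply Lemma~\ref{uniform}. The two inequalities follow from (\ref{area}), (\ref{cross}) and (4). \QED

\vskip1cm

\section{Closed characteristics}

We now let $L\to\infty$. We use the slicing and compactness theorems for integral currents, and the decomposition of an integral 1-cycle into closed Lipschitz curves \cite[4.2.17, 4.2.25, 4.3]{F}.

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm3}.} For $L=1,2,\dots$, let $(\gamma_L,T_L)$ be given by Theorem~\ref{currents}. Pass to a subsequence with $\gamma_L\to\gamma$. For almost every $s$ with $|s|<w/2$, the slice $T_{L,s}$ is an integral 1-cycle in $Y$. The second inequality of Theorem~\ref{currents} says that $\int\chi'(s)\,T_{L,s}(\theta)\,ds\le-1$ for every step function. By Lebesgue differentiation,
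\begin{equation}\label{nonzero}
|T_{L,s}(\theta)|\ge1\qquad\mbox{for almost every }s .
\end{equation}

Put $m=1+L\sigma(s)$. Write the oriented unit tangent vector of $T_{L,s}$, for a fixed metric on $Y$, as $u=xv+u'$ with $u'\in\ker\ell$. The tangent plane of $T_L$ is spanned by $u$ and
$$J_{\gamma_L,L}\,u=-\frac xm\,\partial_s+J_{\gamma_L,L}\,u' .$$
The planes on which $ds$ vanishes do not contribute to almost any slice. So $x\ne0$, and $x>0$ because $ds\wedge\ell$ is non-negative on complex lines. The vector $-(m/x)J_{\gamma_L,L}u$ has $ds$ component $1$, and $\eta_{\gamma_L}$ evaluated on it and $u$ gives $x+m|u'|^2/x$. Here the norm on $\ker\ell$ is the one defined by its complex structure, which does not depend on $m$. The coarea formula now gives
$$\int_{-w/2}^{w/2}e_L(s)\,ds\ \le\ T_L(\tau\eta_{\gamma_L})\ \le\ C_1,\qquad\mbox{where}\quad
e_L(s)=\int_{T_{L,s}}\Bigl(x+\frac{m\,|u'|^2}{x}\Bigr).$$
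By the inequality of arithmetic and geometric means,
\begin{equation}\label{slice}
\int_{T_{L,s}}x\ \le\ e_L(s),\qquad\int_{T_{L,s}}|u'|\ \le\ \frac{e_L(s)}{2\sqrt{1+L\sigma(s)}} .
\end{equation}

By Fatou's lemma, $\liminf e_L(s)<\infty$ for almost every $s$. Fix such an $s$ for which (\ref{nonzero}) holds for all $L$, and take a subsequence on which $e_L(s)$ is bounded. By (\ref{slice}) the cycles $T_{L,s}$ have bounded mass. So a further subsequence converges to an integral 1-cycle $\Gamma$, and $\Gamma\ne0$ by (\ref{nonzero}).

Since $\sigma(s)>0$, the second inequality of (\ref{slice}) shows that $\Gamma$ vanishes on every 1-form which vanishes on $v_{\gamma,s}$. Since $x>0$, it is non-negative on non-negative multiples of $\ell$. So the tangent vector of $\Gamma$ is almost everywhere a positive multiple of $v_{\gamma,s}$. Each closed Lipschitz curve in the decomposition of $\Gamma$ is then a periodic orbit of $v_{\gamma,s}$.

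Thus $\Omega_s+\rho(\gamma)/(1+b(\gamma))$ has a closed characteristic for almost every $s$ with $|s|<w/2$. The form $\rho(\gamma)/(1+b(\gamma))$ lies in $V$ and is $O(\delta)$, and $\delta$ can be taken arbitrarily small. \QED

To apply Theorem~\ref{thm3} we need the manifold $X_0$.

\begin{lemma}\label{bordism}
Let $Y$ be a closed connected oriented 3-manifold and let $e\in H^2(Y;\Z)$. Let $W_+$ and $W_-$ be subspaces of $e^\perp\subset H^1(Y;\Q)$, on each of which the triple cup product vanishes. Then $Y$ is a separating hypersurface in a closed connected oriented 4-manifold $X_0$ such that the image of $H^2(X_0;\R)$ contains $e$ and annihilates $W_++W_-$.
\end{lemma}

\pf An integral basis of $W_\pm$, together with $e$, defines a map $Y\to T^n\times\CP^\infty$. The group $H_3(T^n\times\CP^\infty;\Z)$ is torsion free, and the hypotheses say that every degree three cohomology class vanishes on the image of $[Y]$. So that image is zero. In dimension three, oriented bordism agrees with integral homology. Hence $Y$ bounds a connected oriented 4-manifold over which $e$ and $W_\pm$ extend.

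Let $X_0$ be the union of the two manifolds so obtained, with the orientation of one reversed. The class $e$ extends over $X_0$ by the Mayer-Vietoris sequence. If $y\in H^2(X_0;\R)$ and $x\in W_\pm$, then $x\cup y$ extends over one side of $Y$, so it vanishes on $[Y]$. \QED

When $\Omega=d\theta$ is exact on $Y\times[-1,1]$, Stokes' theorem shows that the helicities of two levels differ by the integral of $\Omega^2$ between them. So at most one level has zero helicity.

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm2}.} The levels of $H$ near $Y$ form a collar, and the periodic orbits on each level are its closed characteristics. Apply Lemma~\ref{bordism} to the two subspaces in (b). By Poincar\'e duality, the image of $H^2(X_0;\R)$ is exactly $\R e=\R[\Omega|_Y]$. So Theorem~\ref{thm3} applies with $V=0$ at every level of the collar, with at most one exception. Each of these levels has a neighborhood in which almost every level carries a periodic orbit. Countably many such neighborhoods cover all of them. \QED

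\noindent{\bf Proof of Theorem~\ref{thm1}.} We may assume that $Y$ is connected. Let $v$ be a nowhere zero vector field preserving $\mu$. Every nowhere zero closed 2-form near $\iota_v\mu$ has the form $\iota_{v'}\mu$, where $v'$ is near $v$ and preserves $\mu$.

If $b_1(Y)>0$, first add a small closed form to make the class of $\iota_v\mu$ rational and non-zero. Choose a 1-form $\ell$ with $\ell(v)=1$. Then
$$\Omega=\iota_v\mu+d(s\ell)$$
is symplectic for small $|s|$, and $\Omega_s=\iota_v\mu+s\,d\ell$. If $b_1(Y)=0$, Theorem~\ref{thm2} shows that $\Omega_s$ has a closed characteristic for almost every small $s$. If $b_1(Y)>0$, take $X_0$ from Lemma~\ref{bordism} with $W_\pm=0$, and let $V$ be a space of closed forms representing all of $H^2(Y;\R)$. Theorem~\ref{thm3} then gives arbitrarily small $s$ and $\rho$ for which $\Omega_s+\rho$ has a closed characteristic.

So the vector fields with a periodic orbit are dense. A further $C^\infty$-small volume-preserving perturbation near the orbit ensures that $1$ is not an eigenvalue of its linearized return map \cite{R}. Having such an orbit is an open condition. \QED

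\begin{ex}\rm\label{examples}
On $T^3\times[-1,1]$, take a constant symplectic form whose three periods on $T^3$ are rationally independent, as in Zehnder \cite{Z}. No level has a closed characteristic. So condition (a) is needed in Theorem~\ref{thm2}, and the parameter $\rho$ is needed in Theorem~\ref{thm3}.

Next let $Y$ be the unit tangent bundle of a closed hyperbolic surface. The horocycle flow is an aperiodic level of a magnetic Hamiltonian (see \cite{G}). The 2-form is exact on $Y$. The triple cup product vanishes because $H^1(Y;\Q)$ is pulled back from the surface. So Theorem~\ref{thm2} applies, and its ``almost every'' cannot be replaced by ``every''.
\end{ex}

\vskip1cm

\section*{Appendix -- Relations with Lee's Family Invariants}

For an almost K\"ahler structure $(\w,J,g)$ and a $J$-anti-invariant 2-form $\alpha$, Lee \cite[Section 1]{L} defines a $g$-orthogonal almost complex structure $J_\alpha$. Its fundamental form is
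$$\frac{(1-|\alpha|^2)\,\w+2\alpha}{1+|\alpha|^2}.$$
If $\gamma=t\w+\gamma^\perp$ is small and self-dual, then $\w+\gamma$ is a positive multiple of this form for
$$\alpha=\frac{\gamma^\perp}{1+t+|\w+\gamma|}.$$
So the limits of solutions of (\ref{intro}) are $(J,\alpha)$-holomorphic in Lee's sense. On a K\"ahler surface $t=0$ for every $\gamma\in\HH$, and $\HH$ is exactly his parameter space of real parts of holomorphic 2-forms.

The two theories differ in how the parameter is confined. In \cite[Section 2]{L} the anti-invariant forms are closed. Integrating one over a curve in a $(1,1)$ class then forces it to vanish along the curve. Here $\gamma^\perp$ is not closed, and that argument is not available. It is replaced by Lemma~\ref{gain}, in which the $L^2$ norm of $\gamma^\perp$ appears as extra room for balls. The balls move with $\gamma$, which is why the blown-up family gives a non-zero count over an arbitrarily small ball of parameters.

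\end{document}
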